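\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\FL}{\mathcal F L^1}
\newcommand{\cc}{\mathfrak c}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
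\newcommand{\cj}{\overline}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Hartree dynamics beyond the normalizability threshold]
{Global dynamics for the focusing Hartree $\Phi^4_3$-model beyond the normalizability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 60H30, 81T08}
\keywords{Hartree equation; focusing Gibbs measure; Gaussian free field; almost sure global well-posedness; quasi-invariance}

\begin{abstract}
Bourgain (1997) constructed global Gibbs dynamics for the focusing Hartree nonlinear Schr\"odinger equation on $\T^3$, with the Bessel potential of order $\beta>2$. Oh, Okamoto, and Tolomeo (2020) showed that the Gibbs measure is not normalizable for $\beta<2$, nor for $\beta=2$ at strong coupling. In this regime the invariant measure argument is unavailable, and no conservation law bounds the solution.

We prove that normalizability is not the threshold for the dynamics. For every $\beta\ge\frac{15}8$ and every coupling constant, Gaussian free field data almost surely generate global solutions of at most polynomial growth. The infinite Gibbs measure is invariant under the resulting flow, and the free field is quasi-invariant. This includes the attractive Coulomb interaction of arbitrary strength.

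The main step is an a priori bound on the potential energy, uniform in the frequency truncation. It rests on a new globalization argument. We encode the self-consistent potential by a word of controlled length, and show that a potential with so short a description cannot concentrate much of the mass of a Gaussian field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Focusing Hartree NLS and its Gibbs measure}

We consider the Hartree nonlinear Schr\"odinger equation (NLS) on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+(V*|u|^2)u=0 .
\end{equation}
The model case is the focusing Bessel potential
\begin{equation}\label{Bessel}
\ft V(n)=\sigma\jb n^{-\beta},\qquad \sigma>0 .
\end{equation}
For $\beta=2$ it has the Coulomb singularity. Ignoring renormalization for the moment, the Gibbs measure of \eqref{NLS} is
\begin{equation}\label{Gibbs0}
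d\rho=\exp\Big(\frac12\int_{\T^3}(V*|u|^2)|u|^2dx\Big)d\mu ,
\end{equation}
where $\mu$ is the complex massive Gaussian free field.

Focusing Gibbs measures go back to Lebowitz, Rose, and Speer \cite{LRS}. On the circle, with a cutoff on the mass, they are finite up to the mass-critical power and the mass of the ground state \cite{LRS,BO94,OST}. These are also the thresholds for blowup on the line. In two dimensions, Brydges and Slade \cite{BS} found that the measure is infinite for the cubic equation, which is again mass-critical. Bourgain \cite{BO97} then turned to \eqref{NLS}. For $\beta>2$ he constructed $\rho$ with a cutoff on the Wick-ordered mass, and used its invariance to obtain global solutions.

Oh, Okamoto, and Tolomeo \cite{OOT} determined where this construction ends. With a mass cutoff or a taming factor, $\rho$ is finite for $\beta>2$ and for $\beta=2$, $\sigma\ll1$. It is infinite for $1<\beta<2$ and for $\beta=2$, $\sigma\gg1$. The local theory of Deng, Nahmod, and Yue \cite{DNY} reaches below $\beta=1$, but Bourgain's globalization argument needs a finite measure. Global solutions of the focusing equation with free field data were therefore known only in the normalizable regime.

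This leaves a basic question: {\it does the dynamics break down when the measure does?} The equation is mass-subcritical for $\beta>1$, so solutions of finite mass are global. The free field, however, has infinite mass, and the divergence in \cite{OOT} comes from configurations in which a soliton has drawn an arbitrarily large mass out of the field. Growth of this kind is observed numerically in the gravitational case \cite{LPT}. It could conceivably run away in finite time. Our main result excludes this on a range of parameters extending past the threshold.

\begin{theorem}\label{THM:0}
Let $V$ be as in \eqref{Bessel}, with $\beta\ge\frac{15}8$ and any $\sigma>0$. Then the renormalized Hartree NLS is almost surely globally well-posed with respect to $\mu$. The $\sigma$-finite Gibbs measure $\rho$ is invariant under the flow, and $\mu$ is quasi-invariant.
\end{theorem}

The precise statements are Theorems \ref{THM:bound} and \ref{THM:GWP}. They are new for $\frac{15}8\le\beta<2$ with any $\sigma$, and for $\beta=2$ with $\sigma$ large.

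\begin{remark}
(i) Random data of infinite mass have been globalized without an invariant probability measure in one dimension, by the high-low method \cite{CO} and through quasi-invariance \cite{FT} (see also \cite{Tz}). The argument given here is of a different kind. Apart from the local theory, it does not use dispersion.

(ii) By the Cameron--Martin theorem, the result also applies to a free field plus any fixed function in $H^1(\T^3)$, for instance a soliton of any size.

(iii) We do not reach the whole mass-subcritical range $\beta>1$, where we expect the theorem to hold. The value $\frac{15}8$ comes from Lemma \ref{LEM:cross} and should not be sharp. We make no claim about the stochastic wave and heat equations of \cite{OOT}, which do not conserve mass.
\end{remark}

\subsection{Main results}

From now on, $V$ is any real and even function such that
\begin{equation}\label{V}
\|P_KV\|_{L^1}\les K^{-\frac{15}8}\qquad\text{for dyadic }K\ge1,
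\end{equation}
where $P_K$ are the Littlewood--Paley projectors. No sign or size condition is imposed. This covers \eqref{Bessel} for $\beta\ge\frac{15}8$ and the periodic Coulomb potential.

We give $\T^3$ the normalized Lebesgue measure and set $e_n=e^{in\cdot x}$. The measure $\mu$ is the law of $\sum_{n\in\Z^3}\jb n^{-1}g_ne_n$, where the $g_n$ are independent standard complex Gaussians. For dyadic $N$, let $\pi_N$ be the projector onto $\{\jb n\le N\}$, and set
\[
\sigma_N=\sum_{\jb n\le N}\frac1{\jb n^{2}},\qquad q_N(u)=|\pi_Nu|^2-\sigma_N,\qquad M_N(u)=\int_{\T^3}q_N(u)\,dx .
\]
Let $\cc_N$ be the Fourier multiplier with symbol $\cc_N(n)=\sum_{\jb\ell\le N}\ft V(n-\ell)\jb\ell^{-2}$. These symbols are uniformly bounded and converge pointwise to a symbol $\cc$. The Wick-ordered potential energy is
\begin{equation}\label{RN}
R_N(u)=\frac12\int_{\T^3}(V*q_N(u))\,q_N(u)\,dx-\jb{\cc_N\pi_Nu,\pi_Nu}+\frac12\sum_{\jb n\le N}\frac{\cc_N(n)}{\jb n^2}.
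\end{equation}
By Lemma \ref{LEM:chaos}, $q_N$, $M_N$, and $R_N$ converge $\mu$-almost surely to limits $:\!|u|^2\!:$, $M$, and $R$. We define
\[
d\rho_N=e^{R_N}d\mu,\qquad d\rho=e^Rd\mu .
\]
In the regime of interest, $\rho$ is infinite even on $\{|M|\le C\}$. Since \cite{OOT} treats real fields and omits the bounded term $\cc_N$, we verify this for the present normalization in Appendix \ref{SEC:A}.

As in \cite{DNY}, the truncated equation is
\begin{equation}\label{NLSN}
i\partial_tu+\Delta u+\NN_N(u)=0,\qquad \NN_N(u)=\pi_N\big[(V*q_N(u))\pi_Nu\big]-\cc_N\pi_Nu .
\end{equation}
It is linear on the high modes. On the low modes it is a Hamiltonian system conserving $M_N$ and $\|\nabla\pi_Nu\|_{L^2}^2-R_N(u)$. Thus it has a global flow $\Phi_N(t)$, which preserves $\rho_N$ by Liouville's theorem.

Our first theorem is the a priori bound. Its proof does not use any local well-posedness theory.

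\begin{theorem}[uniform bound]\label{THM:bound}
Assume \eqref{V}. There exist $\kk,E_0>0$ with the following property. For $E\ge E_0$ and dyadic $N$, let $\OO_{N,E}$ be the set of $u$ such that $R_N(u)\ge-E$ and, for all $|t|\le E^\kk$,
\[
R_N(\Phi_N(t)u)\le E,\qquad \|\pi_N\Phi_N(t)u\|_{H^{-5/8}}+\|q_N(\Phi_N(t)u)\|_{\C^{-9/8}}\le E^2 .
\]
Then $\mu(\OO_{N,E}^c)\le\exp(-E^{\kk/2})$.
\end{theorem}

Combining it with the local theory of \cite{DNY}, recalled in Proposition \ref{PROP:DNY}, we obtain the global dynamics.

\begin{theorem}[global dynamics]\label{THM:GWP}
Assume \eqref{V} and let $s>\frac12$.

\smallskip
\noindent\textup{(i)} For every $T>0$, the truncated solutions $\Phi_N(\cdot)u$ converge in $\mu$-measure in $C([-T,T];H^{-s})$ as $N\to\infty$. For $\mu$-almost every $u$, the limit $v(t)=\Phi(t)u$ solves
\[
i\partial_tv+\Delta v+(V*:\!|v|^2\!:)v-\cc v=0,\qquad v(0)=u,
\]
on $\R$ in the Duhamel sense, and $\|v(t)\|_{H^{-5/8}}\le C(u)\jb t^{2/\kk}$.

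\smallskip
\noindent\textup{(ii)} For all $t,t'\in\R$, we have $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ and $M\circ\Phi(t)=M$ almost everywhere. The measure $\rho$ is invariant under $\Phi(t)$, and
\[
\frac{d\,\Phi(t)_\#\mu}{d\mu}(u)=\exp\big(R(u)-R(\Phi(-t)u)\big).
\]
\end{theorem}

\subsection{Strategy of the proof}

This subsection is heuristic. A soliton of mass $m$ has potential energy of order $m^{\frac{\beta+1}{\beta-1}}$. Taking the mass $m$ out of the free field requires altering the $m^3$ modes with $|n|\les m$. Hence, for $\beta<2$, the gain in energy exceeds the cost in entropy, and no argument at a fixed time can exclude large solitons. We show instead that the {\it dynamics} cannot alter so many modes in a coordinated way.

As long as $R_N\le E$, the law of the solution is dominated by $e^{2E}\mu$. The solution is then a typical free field plus a shift of size $E^{1/2}$ in $H^1$. For $R_N$ to reach $E$, a mass of order $E^{\frac{\beta-1}{\beta+1}}$ must concentrate (Sections \ref{SEC:3} and \ref{SEC:4}).

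Now write $u(t)=U(t)u(0)$, where $U$ is the unitary propagator for the real potential $W=V*q_N(u)$. If $h$ is the concentrated part of $u(t)$, then $\|h\|_{L^2}^2\les|\jb{u(0),U(t)^*h}|$. Suppose that $U(t)^*h$ can be approximated from a deterministic set of cardinality $e^I$. A Gaussian union bound then gives $\|h\|_{L^2}^2\les I^{1/3}$, up to logarithms. So we need $I\ll m^3$.

To achieve this, we follow $h$ by a second function $\wt h$. It evolves in the potential that it predicts itself, and we correct it whenever it has drifted too far in a direction from a prescribed list. Each correction lowers $\|h-\wt h\|_{L^2}^2$ by a fixed amount, while unitarity allows this quantity to grow only slowly. Hence there are few corrections, and their list is the required short description (Section \ref{SEC:5}).

Several ingredients are borrowed. The unitarity of the linear Hartree flow is used in the local theory of \cite{BO97,DNY}. The corrections are those of matching pursuit \cite{MZ}, and the count is in the spirit of Maurey's empirical method \cite{Pi}. The prediction uses soft thresholding \cite{Do}. The idea of steering one trajectory towards another is familiar from data assimilation \cite{AOT}.

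\section{Notations and basic lemmas}

\subsection{Sobolev and Besov spaces}

The letters $K,L,N$ denote dyadic integers. We write $\C^s=B^s_{\infty,\infty}(\T^3)$, $\jb{f,g}=\int f\cj g\,dx$, $\|f\|=\|f\|_{L^2}$, and $\|f\|_{\FL}=\sum_n|\ft f(n)|$. We use the standard estimates (see \cite{BCD})
\begin{equation}\label{prod}
\|wf\|_{H^{-5/8}}\les\|w\|_{\C^{3/4}}\|f\|_{H^{-5/8}},\qquad \|[P_L,w]f\|\les L^{-\frac34}\|w\|_{\C^{3/4}}\|f\| ,
\end{equation}
together with the inequalities of Sobolev, Bernstein, and Gagliardo--Nirenberg. By \eqref{V}, we have $|\ft V(n)|\les\jb n^{-15/8}$ and
\begin{equation}\label{Vconv}
\|V*P_Kf\|_{L^\infty}\les K^{-\frac{15}8}\|P_Kf\|_{L^\infty},\qquad \|V*P_Kf\|_{\FL}\les K^{-\frac38}\|P_Kf\| .
\end{equation}

Let $\{\psi_\ld\}$ be the orthonormal basis of periodized Meyer wavelets \cite[Chapter 3]{Me}. Each $\psi_\ld$ has a dyadic scale $K(\ld)$, and its spectrum lies in $\{\jb n\sim K(\ld)\}$. There are $O(K^3)$ wavelets of scale $K$, and
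\begin{equation}\label{wave}
\|\psi_\ld\|_{L^1}\les K(\ld)^{-\frac32},\qquad \sum_{K(\ld)=K}|\psi_\ld(x)|\les K^{\frac32}.
\end{equation}
With $f_\ld=\jb{f,\psi_\ld}$, we have $\|f\|_{H^1}^2\sim\sum_\ld K(\ld)^2|f_\ld|^2$.

\subsection{Tools from stochastic analysis}

We use the Wiener chaos estimate \cite[Theorem I.22]{Si}: a polynomial $X$ of degree $k$ in Gaussian variables satisfies $\|X\|_{L^p}\le(p-1)^{k/2}\|X\|_{L^2}$ for $p\ge2$. We also use Borell's inequality \cite{Bor}: if $\A\subset\pi_KL^2$ is closed and $\mu(\pi_Ku\in\A)\ge\frac12$, then
\begin{equation}\label{Borell}
\mu\big(\operatorname{dist}_{H^1}(\pi_Ku,\A)\ge r\big)\le e^{-r^2},\qquad r>0 .
\end{equation}

\begin{lemma}\label{LEM:chaos}
For $K\ge2$, set
\[
F_K(u)=K^{\frac1{32}}\Big(\|(\pi_K-\pi_{K/2})u\|_{H^{-5/8}}+\|q_K(u)-q_{K/2}(u)\|_{\C^{-9/8}}+|R_K(u)-R_{K/2}(u)|\Big).
\]
Then $\|F_K\|_{L^p(\mu)}\les p^2K^{-\frac1{32}}$ for $p\ge48$. In particular, $\mu(F_K\ge\frac12)\les\exp(-cK^{\frac1{64}})$. Moreover, $\sup_K\EE_\mu\|\pi_Ku\|_{\C^{-1/2-\kk}}<\infty$ for every $\kk>0$.
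\end{lemma}

\begin{proof}
The first term in the parentheses has $L^2(\mu)$-norm $O(K^{-1/8})$.

The Fourier coefficients of $q_K-q_{K/2}$ are orthogonal in $L^2(\mu)$, vanish for $|k|>2K$, and have variance
\[
\les\sum_{\jb n\sim K}\jb n^{-2}\big(\jb{n-k}^{-2}+\jb{n+k}^{-2}\big)\les K^{-1}.
\]
Thus $P_L(q_K-q_{K/2})(x)$ has variance $O(L^3K^{-1})$. By Bernstein's inequality and the chaos estimate, the second term has $L^p(\mu)$-norm at most
\[
Cp\sum_{L\les K}L^{-\frac98+\frac32+\frac3p}K^{-\frac12}\les pK^{-\frac1{16}}.
\]

By Wick's theorem, $R_K$ is the projection of $\frac12\int(V*|\pi_Ku|^2)|\pi_Ku|^2dx$ onto the fourth homogeneous chaos. Since $\sum_n\jb n^{-2}\jb{n-k}^{-2}\les\jb k^{-1}$, the variance of $R_K-R_{K/2}$ is at most $CK^{-1}\sum_k|\ft V(k)|^2\jb k^{-1}\les K^{-1}$.

The chaos estimate now gives the moment bound. The tail bound follows from Chebyshev's inequality with $p=cK^{1/64}$. The last claim is proved like the bound on the second term, since $P_L\pi_Ku(x)$ has variance $O(L)$.
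\end{proof}

\subsection{Choice of parameters}

In Sections \ref{SEC:3}--\ref{SEC:5}, we fix $N$ and a large number $E$. All constants are independent of both. We set
\begin{equation}\label{param}
m=E^{0.303},\qquad \eps=E^{-0.302},\qquad D=E^{0.452},\qquad \gamma=10^{-4},\qquad T=E^\kk,\qquad \delta=E^{-C_0}.
\end{equation}
Here $m$ bounds the concentrated mass, $\eps$ is the detection threshold, and $D$ bounds the error in the predicted potential. The constant $C_0\ge20$, which fixes the time step $\delta$, is chosen in Section \ref{SEC:3}. The exponent $\kk>0$ is a sufficiently small absolute constant. Let $K_*$ be the smaller of $N$ and the least dyadic integer $\ge E^{200}$.

We write $X\lea Y$ if $X\les E^{C\kk}Y$, where $C$ is an absolute constant independent of $\kk$. This notation absorbs powers of $T$, powers of $\log E$, and $K^\kk$ for $K\les K_*$.

\section{On the truncated dynamics}\label{SEC:3}

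The high modes of \eqref{NLSN} play no role in Theorem \ref{THM:bound}, so we work in $\HH=\pi_NL^2$. By Lemma \ref{LEM:chaos}, there is a constant $C_1$ such that the compact set
\[
\A=\big\{\theta\in\pi_{K_*}L^2:\ \|\theta\|_{\C^{-1/2-\kk}}+\|q_{K_*}(\theta)\|_{\C^{-9/8}}+|R_{K_*}(\theta)|\le C_1\big\}
\]
satisfies $\mu(\pi_{K_*}u\in\A)\ge\frac12$. Set $F_0(u)=\frac14E^{-1/2}\operatorname{dist}_{H^1}(\pi_{K_*}u,\A)$. By \eqref{Borell}, we have $\mu(F_0\ge\frac12)\le e^{-4E}$. Let $\mathcal F$ consist of $F_0$ and of the $F_K$ with $K_*<K\le N$. We define
\[
\G=\big\{u\in\HH:\ R_N(u)\le E,\ \ |M_N(u)|\le E^{\frac13},\ \ F(u)\le1\text{ for all }F\in\mathcal F\big\},
\]
and we write $W(u)=V*q_N(u)$.

\begin{lemma}\label{LEM:dec}
Let $u\in\G$. Then $\pi_{K_*}u=\theta+\phi$ with $\theta\in\A$ and
\begin{gather}
\|\phi\|_{H^1}\les E^{\frac12},\qquad\|\phi\|\lea E^{\frac16},\qquad\|\phi\|_{H^{1/2}}\lea E^{\frac13},\label{phi}\\
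\|P_K(\cj\theta\phi)\|\lea K^{\frac12}E^{\frac16}+E^{\frac13},\qquad\|P_K(\cj\theta\phi)\|_{L^\infty}\lea KE^{\frac12}.\label{thphi}
\end{gather}
Moreover,
\begin{gather}
\|q_N(u)-q_{K_*}(u)\|_{\C^{-9/8}}+|R_N(u)-R_{K_*}(u)|\les E^{-\frac{25}4},\label{tail}\\
\|u\|_{H^{-5/8}}\les E^{\frac12},\qquad\|q_N(u)\|_{\C^{-9/8}}+\|W(u)\|_{\C^{3/4}}\les E .\label{crude}
\end{gather}
\end{lemma}

\begin{proof}
The decomposition and the $H^1$-bound follow from $F_0(u)\le1$. Summing $F_K(u)\le1$ over $K>K_*$ gives \eqref{tail}. In particular, $|M_{K_*}(u)|\les E^{1/3}$.

We have $M_{K_*}(u)=M_{K_*}(\theta)+2\Re\jb{\theta,\phi}+\|\phi\|^2$ and $\|P_K\theta\|_{L^\infty}\lea K^{1/2}$. Hence
\[
\|\phi\|^2\lea E^{\frac13}+\|\phi\|_{H^{1/2}}\les E^{\frac13}+\|\phi\|^{\frac12}E^{\frac14},
\]
which yields \eqref{phi}.

In $P_K(\cj\theta\phi)$, either both factors have frequency $\les K$, or they have comparable frequencies $L\gg K$. The first case contributes $\lea K^{1/2}\|\phi\|$ in $L^2$ and $\lea K\|\phi\|_{H^1}$ in $L^\infty$. The second contributes $\lea\|\phi\|_{H^{1/2}}$ in $L^2$ and $\lea\sum_{L\gg K}K^{3/2}L^{-1/2}\|\phi\|_{H^1}$ in $L^\infty$. This proves \eqref{thphi}.

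Finally, \eqref{crude} follows from the identity
\begin{equation}\label{qexp}
q_{K_*}(u)=q_{K_*}(\theta)+2\Re(\cj\theta\phi)+|\phi|^2,
\end{equation}
the embedding $L^3\subset\C^{-1}$, \eqref{Vconv}, and the bounds $F_K(u)\le1$.
\end{proof}

Let $\Omega_0$ be the set of $g\in\HH$ such that $|R_N(g)|\le E/2$, $|M_N(g)|\le E^{1/3}$, and $F(g)\le\frac12$ for all $F\in\mathcal F$. By the bounds above, $\mu(\Omega_0^c)\les\exp(-cE^{1/3})$. For $g\in\Omega_0$, we set
\[
u(t)=\Phi_N(t)g,\qquad W(t)=W(u(t)),\qquad \tau=\sup\{t\le T:\ u([0,t])\subset\G\},\qquad t_j=j\delta .
\]

By \eqref{NLSN}, \eqref{prod}, and \eqref{crude}, we have $\|\pi_Ku\|+\|\partial_t\pi_Ku\|\les K^3E^2$ on $[0,\tau]$. Therefore $F_K(u(t))$ is Lipschitz in $t\in[0,\tau]$ with constant $(KE)^C$. Likewise $F_0(u(t))$, $R_{K_*}(u(t))$, and $V*q_{K_*}(u(t))\in L^\infty$ are Lipschitz with constant $E^C$. In view of \eqref{tail}, we can fix $C_0$ so that
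\begin{equation}\label{osc}
\|W(t)-W(t')\|_{L^\infty}+|R_N(u(t))-R_N(u(t'))|\le E^{-6}
\end{equation}
for all $t,t'\in[0,\tau]$ with $|t-t'|\le\delta$.

The next proposition is the main step.

\begin{proposition}\label{PROP:main}
There is a set $\Omega_1$ with $\mu(\Omega_1^c)\le\exp(-E^\kk)$ such that, for $g\in\Omega_0\cap\Omega_1$, we have $R_N(u(t_j))\le E/2$ for all $t_j\le\tau$.
\end{proposition}

We first deduce Theorem \ref{THM:bound}. Proposition \ref{PROP:main} is proved in Section \ref{SEC:5}.

\begin{proof}[Proof of Theorem \ref{THM:bound}]
Complex conjugation preserves $\mu$ and reverses time, so it suffices to treat $t\ge0$. The invariance of $\rho_N$ gives, for every Borel set $B$,
\begin{equation}\label{dom}
\mu\big(R_N(g)\ge-E,\ R_N(\Phi_N(t)g)\le E,\ \Phi_N(t)g\in B\big)\le e^E\rho_N\big(B\cap\{R_N\le E\}\big)\le e^{2E}\mu(B).
\end{equation}

Let $F\in\mathcal F$, and let $\Lambda_F$ be the bound on its Lipschitz constant in time found above. If $g\in\Omega_0$ and $F(u(\tau))=1$, then $u(t)$ spends a time at least $(2\Lambda_F)^{-1}$ in $\G\cap\{F\ge\frac12\}$. By \eqref{dom} and Markov's inequality, this has probability at most $2T\Lambda_Fe^{2E}\mu(F\ge\frac12)$. The sum of these probabilities over $F\in\mathcal F$ is $O(e^{-E})$, because $K>E^{200}$ for every $F_K\in\mathcal F$.

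Outside these events, $\tau<T$ forces $R_N(u(\tau))=E$, since $M_N$ is conserved. On $\Omega_1$, this contradicts Proposition \ref{PROP:main} and \eqref{osc}. Hence $\tau=T$ outside a set of measure $O(\exp(-E^\kk))$, and the theorem follows from \eqref{crude}.
\end{proof}

\section{Prediction of the potential}\label{SEC:4}

In this section, time is fixed. We show that a rough knowledge of the wavelet coefficients of $u\in\G$ determines $W(u)$ up to a controlled error. Let
\[
\Lambda=\{\ld:K(\ld)\le E\},\qquad s_\ld=2\eps+E^{2\kk}K(\ld)^{-1}.
\]
For $h\in L^2$, we define the thresholded function and the predicted potential by
\begin{equation}\label{pred}
\Theta h=\sum_{\ld\in\Lambda}\Big(1-\frac{s_\ld}{|h_\ld|}\Big)_+h_\ld\psi_\ld,\qquad \wt W[h]=V*|\Theta h|^2 .
\end{equation}

\begin{proposition}\label{PROP:pred}
Let $u\in\G$ and $h\in L^2$ satisfy
\begin{equation}\label{hyp}
\|h\|\le2\sqrt m,\qquad|\jb{u-h,\psi_\ld}|\le2\eps\quad\text{for all }\ld\in\Lambda .
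\end{equation}
Then the following hold.

\smallskip
\noindent\textup{(i)} $R_N(u)\le E/2$.

\smallskip
\noindent\textup{(ii)} We have $\|\wt W[h]\|_{L^\infty}\les E$. For every $b\in[E^{-5},1]$, we can write $W(u)-\wt W[h]=B+B'$, where $B$ has spectrum in $\{|k|\le E^{201}\}$ and
\[
\|B\|_{\FL}\le D/b,\qquad\|B'\|_{L^\infty}\le b .
\]
\end{proposition}

The proof uses the following lemma, which we establish at the end of the section. Here $\phi$ is as in Lemma \ref{LEM:dec}.

\begin{lemma}\label{LEM:cross}
Under \eqref{hyp}, we have $\|\Theta h\|_{H^1}\les E^{1/2}$ and
\[
\big\||\phi|^2-|\Theta h|^2\big\|_{H^{-3/8}}\lea E^{\frac{37}{60}}\eps^{\frac{11}{20}}\le E^{0.451}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:pred}]
(i) Put $p=2\Re(\cj\theta\phi)+|\phi|^2$. By \eqref{RN} and \eqref{qexp},
\begin{equation}\label{Rexp}
R_{K_*}(\theta+\phi)=R_{K_*}(\theta)+\jb{V*q_{K_*}(\theta),p}+\tfrac12\jb{V*p,p}-2\Re\jb{\cc_{K_*}\theta,\phi}-\jb{\cc_{K_*}\phi,\phi}.
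\end{equation}
The function $V*q_{K_*}(\theta)$ is bounded in $\C^{3/4}\subset H^{5/8}\cap L^\infty$, and \eqref{thphi} gives $\|\cj\theta\phi\|_{H^{-5/8}}\lea E^{1/3}$. Together with \eqref{phi}, this shows that all terms in \eqref{Rexp} except the third are $\lea E^{1/3}$.

For the third term, we use Lemma \ref{LEM:cross} and $L^{16/13}\subset H^{-15/16}$:
\[
|\jb{V*p,p}|\les\|p\|_{H^{-15/16}}^2\lea E^{\frac23}+E^{0.902}+\|\Theta h\|_{L^{32/13}}^4 .
\]
Since $\|\Theta h\|\le\|h\|\le2\sqrt m$, the Gagliardo--Nirenberg inequality gives
\[
\|\Theta h\|_{L^{32/13}}^4\les\|\Theta h\|^{\frac{23}8}\|\Theta h\|_{H^1}^{\frac98}\les m^{\frac{23}{16}}E^{\frac9{16}}\le E^{0.999}.
\]
With \eqref{tail}, this proves (i).

\smallskip
(ii) The first bound follows from $\||\Theta h|^2\|_{L^3}\les E$. By \eqref{qexp},
\[
W(u)-\wt W[h]=V*\big(q_N(u)-q_{K_*}(u)\big)+V*q_{K_*}(\theta)+2V*\Re(\cj\theta\phi)+V*\big(|\phi|^2-|\Theta h|^2\big).
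\]
The first term is $O(E^{-25/4})$ in $L^\infty$, and we put it in $B'$. The last term is $\lea E^{0.451}$ in $\FL$ by \eqref{Vconv} and Lemma \ref{LEM:cross}, and we put it in $B$.

The $K$-th dyadic piece of the second term is $O(K^{-3/4})$ in $L^\infty$ and $O(K^{3/4})$ in $\FL$. We split this term at $K=(E^{1/4}/b)^{4/3}$. The high part is $O(bE^{-1/4})$ in $L^\infty$, and the low part is $O(E^{1/4}/b)$ in $\FL$.

By \eqref{Vconv} and \eqref{thphi}, the $K$-th piece of the third term is $\lea K^{-7/8}E^{1/2}$ in $L^\infty$ and $\lea K^{1/8}E^{1/6}+E^{1/3}$ in $\FL$. We split it at $K=(E/b)^{8/7}$. The high part is $\lea bE^{-1/2}$ in $L^\infty$, and the low part is $\lea E^{1/3}/b$ in $\FL$.

We put the two high parts in $B'$ and the two low parts in $B$. All terms in $B$ have frequencies $O(E^{200})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:cross}]
Let $\ld\in\Lambda$. Then $u_\ld=\theta_\ld+\phi_\ld$, and \eqref{wave} gives $|\theta_\ld|\les K(\ld)^{-1+\kk}$. Hence $|h_\ld-\phi_\ld|\le s_\ld$, and so
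\[
|(\Theta h)_\ld|\le|\phi_\ld|,\qquad|(\Theta h)_\ld-\phi_\ld|\le2s_\ld .
\]
For $\ld\notin\Lambda$, we have $(\Theta h)_\ld=0$ and $|\phi_\ld|\les E^{-1/2}\le\eps$.

Set $f=\phi+\Theta h$ and $\zeta=\phi-\Theta h$, so that $|\phi|^2-|\Theta h|^2=\Re(\cj f\zeta)$. Let $\zeta_K=\sum_{K(\ld)=K}\zeta_\ld\psi_\ld$ and $x_K=\min(E^{1/6},E^{1/2}K^{-1})$. By \eqref{phi} and \eqref{wave}, we have $\|\Theta h\|_{H^1}+\|f\|_{H^1}\les E^{1/2}$ and
\[
\|f\|\lea E^{\frac16},\qquad\|\zeta_K\|\lea x_K,\qquad\|\zeta_K\|_{L^\infty}\lea\eps K^{\frac32}+K^{\frac12}.
\]
Only $O(\log E)$ scales $K$ occur, so it suffices to estimate each $\cj f\zeta_K$.

For $K\le\eps^{-1}$, we simply have $\|\cj f\zeta_K\|\lea E^{1/6}\eps^{-1/2}\le E^{1/3}$. Let $K>\eps^{-1}$, so that $\|\zeta_K\|_{L^\infty}\lea\eps K^{3/2}$. We write $f=f_{\ll K}+f_{\gtrsim K}$ by a smooth frequency cutoff.

\smallskip
\noindent$\bullet$ {\bf Case 1: low frequencies of $f$.} The product $\cj{f_{\ll K}}\zeta_K$ has frequency $\sim K$. By interpolation,
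\[
\|f\|_{L^{40/11}}\les\|f\|^{\frac{13}{40}}\|f\|_{H^1}^{\frac{27}{40}}\lea E^{\frac{47}{120}},\qquad
\|\zeta_K\|_{L^{40/9}}\lea(\eps K^{\frac32})^{\frac{11}{20}}(E^{\frac12}K^{-1})^{\frac9{20}}=\eps^{\frac{11}{20}}E^{\frac9{40}}K^{\frac38}.
\]
H\"older's inequality then gives $\|\cj{f_{\ll K}}\zeta_K\|_{H^{-3/8}}\lea E^{37/60}\eps^{11/20}$.

\smallskip
\noindent$\bullet$ {\bf Case 2: high frequencies of $f$.} Since $L^{8/5}\subset H^{-3/8}$,
\[
\|\cj{f_{\gtrsim K}}\zeta_K\|_{H^{-3/8}}\les\|f_{\gtrsim K}\|\,\|\zeta_K\|_{L^8}\lea x_K^{\frac54}(\eps K^{\frac32})^{\frac34}\le E^{\frac7{12}}\eps^{\frac34}.
\]
The last step holds because the maximum is attained at $K=E^{1/3}$. This bound is smaller than the one in Case 1.
\end{proof}

\section{Encoding of the trajectory}\label{SEC:5}

In this section we prove Proposition \ref{PROP:main}. Let $g\in\Omega_0$, and let $U(t,t')$ be the unitary propagator on $\HH$ of the linear equation
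\begin{equation}\label{lin}
\partial_tf=iH_0f+i\pi_N(W(t)f),\qquad H_0=\Delta-\cc_N .
\end{equation}
Then $u(t)=U(t,0)g$. We write $U_j=U(t_{j+1},t_j)$.

\subsection{Corrections and one time step}

\begin{lemma}\label{LEM:corr}
Let $r,\psi\in\HH$ with $\|\psi\|\le1$ and $|\jb{r,\psi}|>\eta$. Then there is $\omega\in\{\pm1,\pm i\}$ such that $\|r-\frac\eta2\omega\psi\|^2\le\|r\|^2-\frac14\eta^2$.
\end{lemma}

\begin{proof}
Choose $\omega$ with $\Re\jb{r,\omega\psi}\ge\eta/\sqrt2$ and expand the square.
\end{proof}

For a bounded function $w$, we define operators on $\HH$ by
\[
A^\pm(w)=\frac1\delta\int_0^\delta e^{\mp isH_0}\,\pi_Nw\,e^{\pm isH_0}ds,\qquad S(w)=e^{i\delta H_0}e^{i\delta A^+(w)} .
\]
The norm of $A^\pm(w)$ is at most $\|w\|_{L^\infty}$. For real $w$, the operators $A^\pm(w)$ are self-adjoint, $S(w)$ is unitary, and $S(w)^*=e^{-i\delta H_0}e^{-i\delta A^-(w)}$. Given $f\in\HH$, set
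\[
\mathcal D^\pm(f)=\Big\{\frac{A^\pm(e_k)f}{5\sqrt m}:\ |k|\le E^{201}\Big\}.
\]
These vectors have norm at most $1$ if $\|f\|\le5\sqrt m$. For a target accuracy $a\in[E^{-8},m]$, set
\begin{equation}\label{beta}
b(a)=\frac{\sqrt{a/m}}{40\,T}\in[E^{-5},1],\qquad\eta(a)=\frac{a\,b(a)}{40\,TD\sqrt m}.
\end{equation}

\begin{lemma}\label{LEM:step}
Let $t_{j+1}\le\tau$, and let $\wt W=\wt W[h]$ for some $h$ satisfying \eqref{hyp} with $u=u(t_j)$. Let $f,\wt f\in\HH$ with $\|f\|\le3\sqrt m$ and $\|f-\wt f\|^2\le a$. If $|\jb{f-\wt f,\psi}|\le\eta(a)$ for all $\psi\in\mathcal D^+(\wt f)$, then
\[
\|U_jf-S(\wt W)\wt f\|^2\le\|f-\wt f\|^2+\frac{\delta a}T .
\]
The same statement holds with $\mathcal D^+,U_j,S(\wt W)$ replaced by $\mathcal D^-,U_j^*,S(\wt W)^*$.
\end{lemma}

\begin{proof}
Let $r=f-\wt f$, and note that $\|\wt f\|\le4\sqrt m$. Both $W(t)$ and $\wt W$ are $O(E)$ in $L^\infty$. By Duhamel's formula and \eqref{osc},
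\[
U_j=e^{i\delta H_0}\big(1+i\delta A^+(W(t_j))\big)+O(\delta E^{-6}),\qquad S(\wt W)=e^{i\delta H_0}\big(1+i\delta A^+(\wt W)\big)+O(\delta E^{-6})
\]
in operator norm. Therefore
\[
e^{-i\delta H_0}\big(U_jf-S(\wt W)\wt f\big)=r+i\delta A^+(W(t_j))r+i\delta A^+(W(t_j)-\wt W)\wt f+O(\delta E^{-6}\sqrt m).
\]
The second term on the right is orthogonal to $r$ for the real inner product. Hence
\[
\|U_jf-S(\wt W)\wt f\|^2\le\|r\|^2+2\delta\big|\jb{r,A^+(W(t_j)-\wt W)\wt f}\big|+C\delta E^{-6}\sqrt{ma}+C\delta^2E^2m .
\]
We apply Proposition \ref{PROP:pred}\,(ii) with $b=b(a)$ and expand $B$ in its Fourier series. This gives
\[
\big|\jb{r,A^+(B+B')\wt f}\big|\le\frac Db\cdot5\sqrt m\,\eta(a)+4b\sqrt{ma}=\Big(\frac18+\frac1{10}\Big)\frac aT .
\]
The two remaining error terms add up to at most $\delta a/(2T)$, since $a\ge E^{-8}$ and $\delta\le E^{-20}$. The proof for the adjoints is the same.
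\end{proof}

\subsection{The forward scheme}

We construct two vectors $h,\wt h\in\HH$, starting from $h=\wt h=0$. At each grid time $t_j\le\tau$, we carry out three steps. Whenever a choice is to be made, any admissible choice will do.

\smallskip
\noindent{\bf Step 1 (detection).} As long as $|\jb{u(t_j)-h,\psi_\ld}|>\eps$ for some $\ld\in\Lambda$, add $\frac\eps2\omega\pi_N\psi_\ld$ to both $h$ and $\wt h$. Here $\omega$ is given by Lemma \ref{LEM:corr} with $r=u(t_j)-h$. Let $a_j$ be the sum of the vectors added in this step. If, after some addition, either $\|h\|^2>m$ or the total number of detections so far exceeds $m\eps^{-2}$, the scheme {\it halts}.

\smallskip
\noindent{\bf Step 2 (correction).} As long as $|\jb{h-\wt h,\psi}|>\eps$ for some $\psi\in\{\pi_N\psi_\ld\}_{\ld\in\Lambda}\cup\mathcal D^+(\wt h)$, add $\frac\eps2\omega\psi$ to $\wt h$. Here $\omega$ is given by Lemma \ref{LEM:corr} with $r=h-\wt h$.

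\smallskip
\noindent{\bf Step 3 (evolution).} Set $\wt W_j=\wt W[\wt h]$. If $t_{j+1}\le\tau$, replace $h$ by $U_jh$ and $\wt h$ by $S(\wt W_j)\wt h$.

\smallskip
Let $J_1$ and $J_2$ count the detections and the corrections made so far.

\begin{lemma}\label{LEM:forward}
Up to and including the moment at which the scheme halts, if it does, we have
\begin{equation}\label{counts}
\|h\|^2+\tfrac14\eps^2J_1\le2\Re\jb{u(t_j),h},\qquad\|h-\wt h\|^2+\tfrac14\eps^2J_2\le\frac{m\,t_j}T .
\end{equation}
Every Step 2 terminates, and at its end the pair $(u(t_j),\wt h)$ satisfies \eqref{hyp}.
\end{lemma}

\begin{proof}
The quantity $\|h\|^2-2\Re\jb{u,h}=\|u-h\|^2-\|u\|^2$ vanishes initially. It is unchanged in Steps 2 and 3, because $u$ and $h$ evolve under the same unitary operator. It drops by at least $\eps^2/4$ at each detection. This is the first inequality.

We prove the second inequality by induction. Step 1 does not change $h-\wt h$. During Step 2, we have $\|h\|\le\sqrt m$ and $\|\wt h\|\le2\sqrt m$. Thus Lemma \ref{LEM:corr} applies, and each correction lowers $\|h-\wt h\|^2$ by at least $\eps^2/4$. In particular, Step 2 terminates. At its end, the stopping conditions of Steps 1 and 2 give \eqref{hyp}. By \eqref{param},
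\[
\eta(m)=\frac{\sqrt m}{1600\,T^2D}=\frac{E^{-0.3005-2\kk}}{1600}\ge\eps .
\]
So Lemma \ref{LEM:step} applies with $a=m$, and Step 3 increases $\|h-\wt h\|^2$ by at most $\delta m/T$.
\end{proof}

We record each detection and each correction by a letter. It consists of the index $j$, the number of the step, the label $\ld$ or $k$ of the vector used, and $\omega$. The alphabet has at most $E^C$ letters. By Lemma \ref{LEM:forward} and the halting rule, the resulting {\it forward word} has length at most $6m\eps^{-2}$.

The word alone determines all the values of $\wt h$, $\wt W_j$, and $a_j$. Indeed, these can be recomputed by replaying the recorded additions and applying $S(\wt W_j)$, with no reference to $g$, $W$, or $h$. This property is the basis of the union bound below.

\subsection{The backward scheme}

Suppose that the scheme halts at the time $t_{j_*}$, and let $h_*$ be the last value of $h$. For $0\le j\le j_*$, define
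\[
\xi_j=\sum_{i=j}^{j_*}U(t_j,t_i)a_i,\qquad\text{so that}\qquad\xi_j=a_j+U_j^*\xi_{j+1}\quad\text{for }j<j_* .
\]
Since $h_*=\sum_{i\le j_*}U(t_{j_*},t_i)a_i$, we have
\begin{equation}\label{pull}
\jb{u(t_{j_*}),h_*}=\jb{g,\xi_0}.
\end{equation}
Moreover, $\xi_j$ is the difference between $U(t_j,t_{j_*})h_*$ and the value of $h$ just before Step 1 at the time $t_j$. Hence $\|\xi_j\|\le3\sqrt m$.

The next lemma shows that $\xi_0$ can be approximated from a small deterministic set, to any accuracy in the range we need.

\begin{lemma}\label{LEM:back}
For each $a\in[E^{-8},m]$, there is a finite set $\Xi(a)\subset\HH$, independent of $g$, such that
\begin{equation}\label{entropy}
\log\#\Xi(a)\lea I(a):=m\eps^{-2}+D^2m^2a^{-2},
\end{equation}
and the following holds. Whenever the scheme halts, there is $\wt\xi\in\Xi(a)$ with $\|\xi_0-\wt\xi\|^2\le a$.
\end{lemma}

\begin{proof}
Start with $\wt\xi=a_{j_*}=\xi_{j_*}$, and proceed downwards in $j$. Suppose that we are at the index $j+1$. As long as $|\jb{\xi_{j+1}-\wt\xi,\psi}|>\eta(a)$ for some $\psi\in\mathcal D^-(\wt\xi)$, add $\frac12\eta(a)\omega\psi$ to $\wt\xi$, with $\omega$ from Lemma \ref{LEM:corr}. Then replace $\wt\xi$ by $a_j+S(\wt W_j)^*\wt\xi$ and pass to the index $j$.

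Let $J$ count the additions. For $j<j_*$, Step 2 of the forward scheme was completed at $t_j$, so Lemma \ref{LEM:step} applies with $\wt W=\wt W_j$. By induction, Lemmas \ref{LEM:corr} and \ref{LEM:step} give
\[
\|\xi_j-\wt\xi\|^2+\tfrac14\eta(a)^2J\le\frac{a\,(t_{j_*}-t_j)}T\le a .
\]
In particular, $\|\wt\xi\|\le4\sqrt m$ throughout, as Lemma \ref{LEM:corr} requires. By \eqref{beta},
\[
J\le4a\,\eta(a)^{-2}\les T^4D^2m^2a^{-2}.
\]

We record these additions in a {\it backward word}, over an alphabet of at most $E^C$ letters. The final vector $\wt\xi$ is determined by $j_*$, the forward word, and the backward word. Let $\Xi(a)$ be the set of all vectors obtained by replaying an arbitrary index $j_*\le T/\delta$ and two arbitrary words of the allowed lengths. This set does not depend on $g$, and it satisfies \eqref{entropy}.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:main}}

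For $mE^{-\gamma}<L\le E^8$, we set
\[
a(L)=m^2E^{-\gamma}L^{-1}\in[E^{-8},m].
\]
Let $\Omega_1$ be the set of $g$ such that
\begin{align}
\|P_Lg\|&\le E^\kk L^{\frac12}&&\text{for all }L,\label{G1}\\
|\jb{P_Lg,\xi}|&\le E^{C_2\kk}L^{-1}I(a(L))^{\frac12}\|\xi\|&&\text{for all }mE^{-\gamma}<L\le E^8\text{ and }\xi\in\Xi(a(L)).\label{G2}
\end{align}
By Gaussian concentration, \eqref{G1} fails with probability at most $C\exp(-cE^{2\kk})$. For a fixed $\xi$, the variable $\jb{P_Lg,\xi}$ is Gaussian with variance $O(L^{-2}\|\xi\|^2)$. By \eqref{entropy} and a union bound, \eqref{G2} also fails with probability at most $C\exp(-cE^{2\kk})$, provided that the absolute constant $C_2$ is large. Thus $\mu(\Omega_1^c)\le\exp(-E^\kk)$.

Let $g\in\Omega_0\cap\Omega_1$, and suppose for contradiction that the scheme halts. We estimate $\jb{g,\xi_0}=\sum_L\jb{P_Lg,\xi_0}$.

\smallskip
\noindent$\bullet$ {\bf Case 1: $L\le mE^{-\gamma}$.} By \eqref{G1}, these terms contribute $\lea(mE^{-\gamma})^{1/2}\sqrt m=mE^{-\gamma/2}$.

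\smallskip
\noindent$\bullet$ {\bf Case 2: $mE^{-\gamma}<L\le E^8$.} Take $\wt\xi\in\Xi(a(L))$ from Lemma \ref{LEM:back}. We apply \eqref{G1} to $\xi_0-\wt\xi$ and \eqref{G2} to $\wt\xi$:
\begin{align*}
|\jb{P_Lg,\xi_0}|&\lea\big(La(L)\big)^{\frac12}+\frac{\sqrt m}L\Big(\frac{\sqrt m}\eps+\frac{Dm}{a(L)}\Big)\\
&\le mE^{-\frac\gamma2}+\frac{E^\gamma}\eps+\frac{DE^\gamma}{\sqrt m}
=mE^{-\frac\gamma2}+E^{0.3021}+E^{0.3006}\les mE^{-\frac\gamma2}.
\end{align*}
There are $O(\log E)$ such terms.

\smallskip
\noindent$\bullet$ {\bf Case 3: $L>E^8$.} Here $P_La_j=0$ for every $j$. For a solution $f$ of \eqref{lin}, the bounds \eqref{prod} and \eqref{crude} give
\[
\Big|\frac d{dt}\|P_Lf\|\Big|\le\|[P_L,W]f\|\les L^{-\frac34}E\|f\| .
\]
Applying this on each interval $[t_j,t_{j+1}]$, we get $\|P_L\xi_0\|\les TL^{-3/4}E\sqrt m$. By \eqref{G1}, these terms contribute $\lea\sum_{L>E^8}L^{-1/4}E\sqrt m\les1$.

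\smallskip
Altogether, $|\jb{g,\xi_0}|\lea mE^{-\gamma/2}$. For $\kk$ small and $E$ large, \eqref{counts} and \eqref{pull} then give
\[
\|h_*\|^2+\tfrac14\eps^2J_1\le\frac m{10}.
\]
This contradicts both halting conditions. Hence the scheme never halts. By Lemma \ref{LEM:forward}, the hypothesis \eqref{hyp} holds at every $t_j\le\tau$, and Proposition \ref{PROP:pred}\,(i) gives $R_N(u(t_j))\le E/2$. This completes the proof of Proposition \ref{PROP:main}, and hence of Theorem \ref{THM:bound}. \qed

\section{Invariant Gibbs dynamics}

We now prove Theorem \ref{THM:GWP}. It suffices to treat $\frac12<s<\frac58$, and we set $X=H^{-s}(\T^3)$. The only dynamical result that we take from the literature is the following local theory.

\begin{proposition}[Deng--Nahmod--Yue \cite{DNY}]\label{PROP:DNY}
Let $\ft V$ be real and even, with $|\ft V(n)|\les\jb n^{-1}$. There exist $C,c>0$ such that, for every small $\tau_0>0$, there is a Borel set $\Sigma_{\tau_0}\subset X$ with $\mu(\Sigma_{\tau_0}^c)\le C\exp(-\tau_0^{-c})$ on which $\Phi_N(\cdot)u$ converges in $C([-\tau_0,\tau_0];X)$ as $N\to\infty$.
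\end{proposition}

This is the local-in-time part of the proof of \cite[Theorem 1.3]{DNY}, which allows a slightly slower decay of $\ft V$. That theorem is stated for defocusing potentials with $|\ft V(0)|=1$. The sign is needed there only to normalize the Gibbs measure, and $\ft V(0)$ is removed by a gauge transform. The local result is used for the focusing equation in the same way in \cite[Section 1.1]{OOT}. The data in \cite{DNY} are $\pi_Nu$, and adding the free evolution of $(1-\pi_N)u$ does not affect convergence.

From now on, $T>0$ is arbitrary, and $E\ge E_0$ satisfies $E^\kk\ge T$. By \eqref{dom}, which holds equally for the flow on all of $X$, we have
\begin{equation}\label{ac}
\mu\big(\OO_{N,E}\cap\Phi_N(t)^{-1}B\big)\le e^{2E}\mu(B)
\end{equation}
for all $N$, all $|t|\le T$, and all Borel sets $B\subset X$. By Theorem \ref{THM:bound}, the measures $\Phi_N(t)_\#\mu$ are thus absolutely continuous with respect to $\mu$, uniformly in $N$ and $|t|\le T$.

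\subsection{Convergence of the truncated dynamics}

Let $\eta>0$. Fix $E$ such that $\exp(-E^{\kk/2})\le\eta$. Then take $n$ so large that $\tau_0=T/n$ satisfies $ne^{2E}\mu(\Sigma_{\tau_0}^c)<\eta$. By Egorov's theorem and inner regularity, there is a compact set $\mathcal K\subset\Sigma_{\tau_0}$ with $ne^{2E}\mu(\mathcal K^c)\le\eta$ on which the convergence in Proposition \ref{PROP:DNY} is uniform. Each map $u\mapsto\Phi_N(\cdot)u$ is continuous, so the limit is uniformly continuous on $\mathcal K$. By \eqref{ac}, the set
\[
\mathcal S_N=\OO_{N,E}\cap\{u:\ \Phi_N(j\tau_0)u\in\mathcal K\text{ for }0\le j<n\}
\]
has measure at least $1-2\eta$. An induction over the $n$ intervals $[j\tau_0,(j+1)\tau_0]$ shows that
\[
\sup_{u\in\mathcal S_N\cap\mathcal S_{N'}}\|\Phi_N(\cdot)u-\Phi_{N'}(\cdot)u\|_{C([0,T];X)}\longrightarrow0\qquad\text{as }N,N'\to\infty .
\]
The same argument applies for negative times. Since $\eta$ is arbitrary, $\Phi_N(\cdot)u$ is Cauchy in measure in $C([-T,T];X)$. We call its limit $\Phi(\cdot)u$.

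Passing to the limit in Theorem \ref{THM:bound}, we obtain
\[
\mu\Big(\sup_{|t|\le E^\kk}\|\Phi(t)u\|_{H^{-5/8}}>E^2+1\Big)\le\exp(-E^{\kk/2}).
\]
The polynomial bound in Theorem \ref{THM:GWP}\,(i) follows from the Borel--Cantelli lemma along $E=2^j$.

\subsection{Properties of the limit}

\begin{lemma}\label{LEM:transfer}
We have $\Phi(t)_\#\mu\ll\mu$. Let $G_N$ and $G$ be Borel maps from $X$ to a separable Banach space, with $G_N\to G$ in measure. Then $G_N\circ\Phi_N(t)\to G\circ\Phi(t)$ in measure.
\end{lemma}

\begin{proof}
The bound $\mu(\Phi_N(t)^{-1}B)\le\exp(-E^{\kk/2})+e^{2E}\mu(B)$ passes to $\Phi(t)$ for open sets $B$. By outer regularity it then holds for all Borel sets, which gives the first claim.

By uniform absolute continuity, $(G_N-G)\circ\Phi_N(t)\to0$ in measure. By Lusin's theorem, $G$ is uniformly continuous on a compact set of measure close to $1$. Both $\Phi_N(t)u$ and $\Phi(t)u$ lie in this set with probability close to $1$, uniformly in $N$. Hence $G\circ\Phi_N(t)\to G\circ\Phi(t)$ in measure.
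\end{proof}

Taking $G_N=\Phi_N(t')$ and $G_N=M_N$ in Lemma \ref{LEM:transfer} gives the group property and the conservation of $M$.

Next, by Lemma \ref{LEM:chaos} and \eqref{prod}, $\NN_N(u)$ converges in $H^{-5/8}$ to $\NN(u)=(V*:\!|u|^2\!:)u-\cc u$ for almost every $u$. By Lemma \ref{LEM:transfer} and Fubini's theorem, $\NN_N(\Phi_N(t)u)\to\NN(\Phi(t)u)$ in measure with respect to $dt\otimes\mu$. On $\OO_{N,E}$, we have $\|\NN_N(\Phi_N(t)u)\|_{H^{-5/8}}\les E^4$ for $|t|\le T$. The bounded convergence theorem therefore allows us to pass to the limit in Duhamel's formula for \eqref{NLSN}. This proves Theorem \ref{THM:GWP}\,(i).

It remains to prove invariance. Let $G\ge0$ be bounded and continuous on $X$, and let $0\le\chi\in C_c(\R)$. The invariance of $\rho_N$ gives
\begin{multline*}
\int G(\Phi_N(t)u)\,\chi(R_N(u))\,\chi(R_N(\Phi_N(t)u))\,e^{R_N(u)}d\mu\\
=\int G(u)\,\chi(R_N(\Phi_N(-t)u))\,\chi(R_N(u))\,e^{R_N(u)}d\mu .
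\end{multline*}
The integrands are uniformly bounded, and they converge in measure by Lemma \ref{LEM:transfer}. So the identity holds with the index $N$ removed. It is an identity between finite measures, and hence extends to all Borel functions $G\ge0$. Letting $\chi\uparrow1$, we obtain $\Phi(t)_\#\rho=\rho$. The formula for the density follows by writing $d\mu=e^{-R}d\rho$. This completes the proof of Theorem \ref{THM:GWP}. \qed

\appendix

\section{On the non-normalizability of the Gibbs measure}\label{SEC:A}

The following statement adapts the non-normalizability result of \cite{OOT} to our normalization. It is not used in the proofs above.

\begin{proposition}
Let $V$ be as in \eqref{Bessel}. Suppose that $\frac{15}8\le\beta<2$, or that $\beta=2$ and $\sigma$ is sufficiently large. Then $\rho(|M|\le C)=\infty$ for some $C>0$.
\end{proposition}

\begin{proof}
Let $u$ have law $\mu$. For large $L$, let $f$ be the $L^2$-normalized multiple of $\sum_{\jb n\le L}e_n$. Set
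\[
v=u-\tfrac12\pi_Lu+\alpha f,\qquad\alpha^2=\tfrac34\sigma_L\sim L .
\]
The law $\nu$ of $v$ has relative entropy $O(L^3)$ with respect to $\mu$. The variable $M(v)$ has mean zero and variance $O(1)$. Thus $\mathcal B=\{|M|\le C\}$ satisfies $\nu(\mathcal B)\ge\frac12$ for a large absolute constant $C$. The conditioned measure $\nu(\,\cdot\,|\mathcal B)$ then also has relative entropy $O(L^3)$.

Write $p=2\Re(\cj u(v-u))+|v-u|^2=\alpha^2|f|^2+p'$. The function $p'$ has the constant mean $-\frac34\sigma_L$. Its $k$-th Fourier coefficient has variance $O(\min(\jb k^{-1},L\jb k^{-2}))$. Hence $\EE\|p'\|_{H^{-5/8}}^2\les L^2$. On the other hand,
\[
\big\|\alpha^2|f|^2\big\|_{H^{-\beta/2}}^2\sim L^{5-\beta},\qquad\big\|\alpha^2|f|^2\big\|_{H^{-5/8}}\les L^{\frac{15}8}.
\]
The expansion \eqref{Rexp}, with $\theta=u$, $\phi=v-u$, and the cutoff removed, now gives
\[
\EE\Big|R(v)-\frac\sigma2\big\|\alpha^2|f|^2\big\|_{H^{-\beta/2}}^2\Big|\les\sigma L^{\frac{7-\beta}2}.
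\]
By Jensen's inequality applied to $\nu(\,\cdot\,|\mathcal B)$,
\[
\log\rho(\mathcal B)\ge\sigma\big(cL^{5-\beta}-C'L^{\frac{7-\beta}2}\big)-C'L^3,
\]
with $c$ and $C'$ independent of $\sigma$ and $L$. In both cases, the right-hand side tends to infinity with $L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOT} A.~Azouani, E.~Olson, E.\,S.~Titi, {\it Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014), 277--304.

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, {\it Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{Bor} C.~Borell, {\it The Brunn--Minkowski inequality in Gauss space}, Invent. Math. 30 (1975), 207--216.

\bibitem{BO94} J.~Bourgain, {\it Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{BO97} J.~Bourgain, {\it Invariant measures for the Gross--Piatevskii equation}, J. Math. Pures Appl. 76 (1997), 649--702.

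\bibitem{BS} D.~Brydges, G.~Slade, {\it Statistical mechanics of the 2-dimensional focusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 182 (1996), 485--504.

\bibitem{CO} J.~Colliander, T.~Oh, {\it Almost sure well-posedness of the cubic nonlinear Schr\"odinger equation below $L^2(\T)$}, Duke Math. J. 161 (2012), 367--414.

\bibitem{DNY} Y.~Deng, A.\,R.~Nahmod, H.~Yue, {\it Invariant Gibbs measure and global strong solutions for the Hartree NLS equation in dimension three}, J. Math. Phys. 62 (2021), 031514; arXiv:2101.11100.

\bibitem{Do} D.\,L.~Donoho, {\it De-noising by soft-thresholding}, IEEE Trans. Inform. Theory 41 (1995), 613--627.

\bibitem{FT} J.~Forlano, L.~Tolomeo, {\it Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations}, arXiv:2205.11453.

\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, {\it Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988), 657--687.

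\bibitem{LPT} D.\,G.~Levkov, A.\,G.~Panin, I.\,I.~Tkachev, {\it Gravitational Bose--Einstein condensation in the kinetic regime}, Phys. Rev. Lett. 121 (2018), 151301.

\bibitem{MZ} S.~Mallat, Z.~Zhang, {\it Matching pursuits with time-frequency dictionaries}, IEEE Trans. Signal Process. 41 (1993), 3397--3415.

\bibitem{Me} Y.~Meyer, {\it Wavelets and operators}, Cambridge University Press, 1992.

\bibitem{OOT} T.~Oh, M.~Okamoto, L.~Tolomeo, {\it Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity}, Mem. Amer. Math. Soc. 304 (2024); arXiv:2009.03251.

\bibitem{OST} T.~Oh, P.~Sosoe, L.~Tolomeo, {\it Optimal integrability threshold for Gibbs measures associated with focusing NLS on the torus}, Invent. Math. 227 (2022), 1323--1429.

\bibitem{Pi} G.~Pisier, {\it Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. 5, \'Ecole Polytechnique.

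\bibitem{Si} B.~Simon, {\it The $P(\varphi)_2$ Euclidean (quantum) field theory}, Princeton University Press, 1974.

\bibitem{Tz} N.~Tzvetkov, {\it Quasi-invariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015), e28.

\end{thebibliography}

\end{document}
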